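\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\d}{\mathrm{d}}
\renewcommand{\i}{\mathrm{i}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sinc}{\operatorname{sinc}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Hi}{\mathsf{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}

\title{The Schmid Transition for a Particle in an Ohmic Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a quantum particle in a cosine potential, coupled to an Ohmic bosonic field, has a localization transition exactly at friction $\alpha=1$, for every mass and every height of the potential. We also prove that the discrete Gaussian chain with $1/r^2$ interaction has its roughening transition exactly at $\beta=1$. The proofs combine an exact determinant formula at the critical coupling with an estimate on the soft modes of a Feshbach-Schur operator.
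\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns a particle on the line that moves in a periodic potential and interacts with a massless bosonic field. Formally, its Hamiltonian is
\begin{equation}\label{eq:H}
H=\frac{p^2}{2M}-V\cos x+\int_0^\infty \nu\,\big(a(\nu)-g(\nu)x\big)^*\big(a(\nu)-g(\nu)x\big)\,\d\nu .
\end{equation}
The field is Ohmic, which means that $\nu g(\nu)^2\to\eta/\pi$ as $\nu\to0$, where $\eta>0$ is the friction coefficient. We set $\alpha:=2\pi\eta$. This is the Caldeira-Leggett model \cite{CL} of a Josephson junction shunted by a resistor.

We show that at zero temperature the potential has no effect on the static mobility if $\alpha<1$, and that it localizes the particle if $\alpha>1$. Neither statement requires any parameter to be small or large.

This phase diagram was predicted by Schmid \cite{Sc} and Bulgadaev \cite{Bu} from expansions at small and at large $V$; see also \cite{GHM,FZw}. The Bethe ansatz solution of the scaling limit \cite{FLS} supports it. Whether the critical value is really independent of $M$ and $V$ has been disputed in recent years. The transition was questioned on experimental grounds in \cite{Mu}, and a strongly curved phase boundary was proposed in \cite{MSOA}. The numerical work \cite{Pa} and the experiment \cite{Ku} favor the original prediction.

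The closest rigorous results concern the version of the model in discrete time, the integer-valued Gaussian chain with $1/r^2$ interaction. Kjaer and Hilhorst \cite{KH} found an interaction for which the chain is self-dual at $\beta=1$, and computed its correlations there. Fr\"ohlich and Zegarlinski \cite{FZ} proved localization for large $\beta$ and logarithmic fluctuations for small $\beta$. Garban \cite{Ga} proved, for small $\beta$, that the scaling limit is that of the real-valued chain at the same temperature, as predicted in \cite{SH}. To our knowledge, neither phase has been established up to the critical point in either model. We do this for both phases of both models.

Our method bears some resemblance to that of Chen, Faupin, Fr\"ohlich and Sigal \cite{CFFS}. To study a dressed electron at distance $\sigma$ from threshold, they absorb one part of the field exactly into the particle, and apply a single Feshbach-Schur reduction to the modes below $\sigma$. Translation invariance then identifies the leading action of these modes. No flow of effective Hamiltonians has to be followed. This matters for \eqref{eq:H}, where such a flow would have to pass from weak to strong coupling. We work in imaginary time. The part of the field that we absorb exactly is a \emph{critical} Ohmic field, and the soft modes are controlled by an estimate of Mermin-Wagner type (compare \cite{MS}).

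Two ideas come from physics. The model with $\alpha=1$ is related to free fermions \cite{GHM,CKLM}. The model with $\alpha<1$ can be viewed as a free fermion scatterer subject to Ohmic phase noise \cite{KN,SS}. What we add is an exact form of this picture that covers all values of the parameters, an invertibility bound that is uniform in the noise, and an analytic interpolation that reduces the problem to weak scattering.

The main symbols are collected in Appendix \ref{app:notations}.\\

\noindent\textbf{Definition of the model}\\
Let the integer $N\ge3$ be the inverse temperature; the unit of time is arbitrary. Set $\T:=\R/N\Z$, $\T^*:=\frac{2\pi}{N}\Z$ and $\hat f(\omega):=\int_\T f(t)e^{-\i\omega t}\d t$. Integrating out the field in the thermal state of \eqref{eq:H} gives a measure on paths $x:\T\to\R$, with memory kernel
\[
\Gamma(\omega)=2\int_0^\infty \nu g(\nu)^2\frac{\omega^2}{\omega^2+\nu^2}\,\d\nu .
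\]
As is customary, we take this measure as the definition of the model. We assume only that $\Gamma$ is even, continuous, positive for $\omega\ne0$, and that
\begin{equation}\label{eq:Gamma}
\big|\Gamma(\omega)-\eta|\omega|\big|\le C\omega^2,\qquad\omega\in\R .
\end{equation}
This covers $\Gamma=\eta|\omega|$, as well as Drude and sharp ultraviolet cutoffs. Let
\[
G_0(\omega):=\big(M\omega^2+\Gamma(\omega)\big)^{-1}.
\]
Under the free expectation $\langle\cdot\rangle_0$, the path $x$ is the sum of a constant, uniform in $[0,2\pi)$, and an independent centered Gaussian process with covariance $N^{-1}\sum_{\omega\in\T^*\setminus\{0\}}G_0(\omega)e^{\i\omega(t-s)}$. The interacting expectation and the \emph{relative mobility} are
\begin{equation}\label{eq:mu}
\langle\,\cdot\,\rangle:=\frac{\langle\,\cdot\,e^{V\int_\T\cos x(t)\d t}\rangle_0}{\langle e^{V\int_\T\cos x(t)\d t}\rangle_0},
\qquad
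\mu_N(\omega):=\frac{\langle|\hat x(\omega)|^2\rangle}{N\,G_0(\omega)} .
\end{equation}
One has $0\le\mu_N\le1$; see \eqref{eq:muS}.\\

\noindent\textbf{Main results}\\
All our bounds are uniform in $N$. They therefore hold in every zero temperature limit.

\begin{theorem}\label{thm:main}
Let $M,V,\alpha>0$ and assume \eqref{eq:Gamma}. There are $C,c,\gamma>0$ such that, for all $N$ and all $\omega\in\T^*$ with $0<|\omega|\le c$:
\begin{itemize}
\item[(i)] if $\alpha<1$, then $\mu_N(\omega)\ge1-C|\omega|^\gamma$;
\item[(ii)] if $\alpha>1$, then $\mu_N(\omega)\le C|\omega|^\gamma$;
\item[(iii)] if $\alpha=1$, then $c\le\mu_N(\omega)\le1-c$.
\end{itemize}
\end{theorem}

We do not determine the optimal $\gamma$, nor the value of the mobility at $\alpha=1$.

Next, let $J(r)\ge0$ satisfy $r^2J(r)\to1$ as $r\to\infty$. The discrete Gaussian chain is the measure on $n:\Z/N\Z\to\Z$, modulo constants, with weight
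\[
\exp\Big(-\beta\sum_{j\in\Z/N\Z}\ \sum_{r\ge1}J(r)(n_j-n_{j+r})^2\Big).
\]
For $f\in\R^N$ with $\sum_jf_j=0$, let $v(f)$ be the variance of $f\cdot n$ in the real-valued chain with the same weight. We write $\hat f(k):=\sum_jf_je^{-\i kj}$ for $k$ in $\mathbb B:=(\T^*\cap(-\pi,\pi])\setminus\{0\}$.

\begin{theorem}\label{thm:chain}
Let $\beta>0$. There are $C,c,\gamma>0$ such that the following holds for all $N$ and $f$, with $e(f):=N^{-1}\sum_{k\in\mathbb B}|k|^{\gamma-1}|\hat f(k)|^2$.
\begin{itemize}
\item[(i)] If $\beta<1$, then $v(f)-\langle(f\cdot n)^2\rangle$ and $1-e^{-v(f)/2}\langle e^{f\cdot n}\rangle$ both lie in $[0,Ce(f)]$.
\item[(ii)] If $\beta>1$, then $\langle(f\cdot n)^2\rangle\le Ce(f)$. In particular $\sup_{N,j}\langle(n_j-n_0)^2\rangle<\infty$.
\item[(iii)] If $\beta=1$ and $\sum_r|r^2J(r)-1|<\infty$, then $cv(f)\le\langle(f\cdot n)^2\rangle\le(1-c)v(f)$.
\end{itemize}
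\end{theorem}

If $f\cdot n$ is a smooth average on a scale $\ell$, then $v(f)$ is of order one and $e(f)=O(\ell^{-\gamma})$. Thus the integer-valued and the real-valued chain have the same scaling limit for every $\beta<1$. For $J(r)=r^{-2}$, the chain is localized if and only if $\beta>1$.\\

\noindent\textbf{Physical interpretation of the results}\\
The mobility at imaginary frequency is $|\omega|G_0(\omega)\mu_N(\omega)$. By Theorem \ref{thm:main}, its static limit at zero temperature is $1/\eta$ for $\alpha<1$ and $0$ for $\alpha>1$. For a Josephson junction, $x$ is the phase difference and $1/\alpha$ is the shunt resistance in units of $h/4e^2$. In this model the junction is therefore insulating above $h/4e^2$ and superconducting below it, whatever the ratio of Josephson to charging energy. The transition is also visible in the spreading of the path.

\begin{corollary}
Let $d_N(t):=\langle(x(t)-x(0))^2\rangle$ and $1\le t\le N/2$. If $\alpha<1$, then $|d_N(t)-\frac4\alpha\log t|\le C$. If $\alpha>1$, then $d_N(t)\le C$. If $\alpha=1$, then $c\log t-C\le d_N(t)\le(4-c)\log t+C$.
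\end{corollary}

\begin{proof}
We have $d_N(t)=N^{-1}\sum_{\omega\neq0}|1-e^{\i\omega t}|^2G_0(\omega)\mu_N(\omega)$. With $\mu_N$ replaced by $1$, this sum equals $\frac4\alpha\log t+O(1)$. With $\mu_N$ replaced by $\min(1,|\omega|^\gamma)$, it is bounded. Now apply Theorem \ref{thm:main}.
\end{proof}

\noindent\textbf{Strategy of the proof}\\
Duality and correlation inequalities reduce the non-critical cases to one statement. Consider integer charges on $\Z/N\Z$ such that a pair of opposite unit charges at distance $t$ has weight about $t^{-2\Delta}$. We must show that the gas does not screen if $\Delta>1$, however large its density.

We split the energy kernel of this gas as $U=B+(U-B)$. Here $B$ is the electrostatic energy of a ring of planar conductors separated by narrow gaps. It has $\Delta=1$. The remainder is represented by a logarithmically correlated random phase $\varphi=e^{\i h}$. For fixed $h$, the sum over the charges is a theta function. It is also a determinant of the Feshbach-Schur operator
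\[
W(\varphi)=\varphi+K\varphi K ,
\]
where $K$ is the Hilbert transform restricted to the conductors. The screening at frequency $k$ is then bounded in terms of $\Pi_kW(\varphi)^{-1}\Pi_k$, where $\Pi_k$ projects onto the frequencies below $k$.

Because of the gaps, $W_\lambda=\varphi+\lambda K\varphi K$ is invertible for $\lambda$ near $[0,1]$, uniformly in $h$. For small $\lambda$, a soft mode of $h$ acts on $W_\lambda^{-1}f$ essentially by multiplication with a phase. This removes a fixed fraction of the low frequency weight at each scale, so $\Pi_kW_\lambda^{-1}f$ decays like a power of $k$. Analyticity in $\lambda$ carries a smaller power to $\lambda=1$.\\

\noindent\textbf{Organization of the paper}\\
Section \ref{sec:reduction} states the result on the lattice gas and derives Theorems \ref{thm:main} and \ref{thm:chain} from it. Section \ref{sec:det} contains the determinant formula, Section \ref{sec:FS} the invertibility bound, and Section \ref{sec:soft} the soft mode estimate and the end of the proof. The correlation inequalities and the capacity estimates are proven in Appendices \ref{app:corr} and \ref{app:cap}.

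The positive constants $C,c,\gamma$ may change between occurrences. They never depend on $N$ or on a frequency.

\section{Reduction to a lattice Coulomb gas}\label{sec:reduction}

A \emph{kernel of index} $\Delta\in(0,\infty)$ is an even, continuous, strictly positive function $U$ on $[-\pi,\pi]\setminus\{0\}$ such that $|k|U(k)\to2\pi\Delta$ as $k\to0$. We call it \emph{critical} if $U(k)=2\pi/|k|+O(1)$. It acts on vectors of sum zero as a Fourier multiplier, so that $\langle q,Uq\rangle=N^{-1}\sum_{k\in\mathbb B}U(k)|\hat q(k)|^2$.

Let $\cQ:=\{q\in\Z^N:\sum_jq_j=0\}$, and let $p:\Z\to(0,\infty)$ be even and bounded. We denote by $\langle\cdot\rangle_{U,p}$ the expectation on $\cQ$ with weight $e^{-\frac12\langle q,Uq\rangle}\prod_jp(q_j)$. The \emph{screened fraction} is
\[
s_{U,p}(k):=U(k)\,N^{-1}\langle|\hat q(k)|^2\rangle_{U,p},\qquad k\in\mathbb B .
\]
The subscript $p$ is omitted if $p\equiv1$.

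\begin{theorem}\label{thm:gas}
Let $U$ be a kernel of index $\Delta$. For all $N$ and $k\in\mathbb B$:
\begin{itemize}
\item[(i)] if $\Delta>1$, then $s_U(k)\le C|k|^\gamma$;
\item[(ii)] if $\Delta<1$, then $s_U(k)\ge1-C|k|^\gamma$;
\item[(iii)] if $U$ is critical, then $c\le s_U(k)\le1-c$.
\end{itemize}
\end{theorem}

This theorem is proven in Section \ref{sec:soft}. Here we derive its consequences, starting with the usual duality.

\begin{lemma}\label{lm:dual}
Let $\varpi$ be a positive $1$-periodic measure on $\R$ with Fourier coefficients $p$, and let $A:=4\pi^2/U$. Give $y\in\R^N/\Z(1,\dots,1)$ the weight $e^{-\frac12\langle y,Ay\rangle}\prod_j\varpi(\d y_j)$. Then, for real $f$ of sum zero and $k\in\mathbb B$,
\begin{align}
\langle e^{f\cdot y}\rangle&=e^{\frac12\langle f,A^{-1}f\rangle}\big\langle\cos(2\pi q\cdot A^{-1}f)\big\rangle_{U,p},\label{eq:dual1}\\
A(k)N^{-1}\langle|\hat y(k)|^2\rangle&=1-s_{U,p}(k).\label{eq:dual2}
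\end{align}
\end{lemma}

\begin{proof}
By mollification we may take $\varpi$ smooth. Expand $\prod_j\varpi(y_j)$ in a Fourier series. Integration over the constant mode of $y$ restricts the sum to $\cQ$, and the remaining Gaussian integral gives \eqref{eq:dual1}. The terms of second order in $f$ give \eqref{eq:dual2}.
\end{proof}

If $p\equiv1$, then $y$ is integer-valued, and its increments form the gas with kernel $U^*(k):=4\pi^2/(|1-e^{\i k}|^2U(k))$. Hence
\begin{equation}\label{eq:selfdual}
s_U+s_{U^*}=1 .
\end{equation}
The kernel $U^*$ has index $1/\Delta$, and it is critical if $U$ is.

\begin{proof}[Proof of Theorem \ref{thm:chain}]
The chain is the measure of Lemma \ref{lm:dual} with $p\equiv1$ and
\[
A(k)=4\beta\sum_{r\ge1}J(r)(1-\cos kr)=2\pi\beta|k|\,(1+o(1)).
\]
Thus $v(f)=\langle f,A^{-1}f\rangle$, and $U=4\pi^2/A$ has index $1/\beta$. Under the hypothesis of (iii), $A(k)=2\pi|k|+O(k^2)$, so $U$ is critical. The bounds on variances follow from \eqref{eq:dual2} and Theorem \ref{thm:gas}. The remaining bound follows from \eqref{eq:dual1} and $0\le1-\cos z\le z^2/2$.
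\end{proof}

\begin{corollary}\label{cor:p}
Suppose that $p(n)^2\le e^bp(n+1)p(n-1)$ for some $b\ge0$ and all $n$. If $U$ has index $\Delta<1$, then $s_{U,p}(k)\ge1-C|k|^\gamma$. If $U$ is critical, then $s_{U,p}(k)\ge c$.
\end{corollary}

\begin{proof}
Lemma \ref{lm:wells} gives $s_{U,p}\ge\frac{U}{U+b+2}\,s_{U+b+2}$. Apply Theorem \ref{thm:gas} to $U+b+2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:Gamma}, $G_0(\omega)=2\pi/(\alpha|\omega|)+O(1)$ near $0$, and $\omega^2G_0(\omega)$ is bounded above and below by positive multiples of $\min(1,|\omega|)$. We write $I_j:=[j,j+1)$, $k_l:=k+2\pi l$ and $\sinc z:=z^{-1}\sin z$.

\emph{Step 1: the gas in continuous time.} Expanding the exponential in \eqref{eq:mu} produces a random signed measure $q=\sum_i\pm\delta_{t_i}$ on $\T$. Its law is that of Poisson charges, of intensity $V/2$ for each sign, restricted to total charge zero and weighted by
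\[
e^{-\frac12\mathcal E(q)},\qquad \mathcal E(q):=N^{-1}\sum_{\omega\ne0}G_0(\omega)|\hat q(\omega)|^2 .
\]
The Gaussian integration used for Lemma \ref{lm:dual} gives
\begin{equation}\label{eq:muS}
1-\mu_N(\omega)=G_0(\omega)N^{-1}\langle|\hat q(\omega)|^2\rangle .
\end{equation}

For fixed $N$, this gas is the limit as $m\to\infty$ of neutral integer charges $q_t$ at the points $t\in m^{-1}\Z/N\Z$, with weight
\begin{equation}\label{eq:mesh}
\exp\Big(-\frac12\mathcal E(q)-\log\frac{2m}{V}\sum_tq_t^2\Big).
\end{equation}
Indeed, independent charges with weights $(V/2m)^{q_t^2}$ converge in law to the Poisson charges, and all moments of $\sum_t|q_t|$ stay bounded. The weight \eqref{eq:mesh} is a lattice Gaussian. By Lemma \ref{lm:ginibre}(a), variances increase when its quadratic form is decreased. All comparisons below are made at finite $m$, and then $m\to\infty$.

First we drop $\mathcal E$ and the neutrality condition, which is the limit of a large quadratic term. This gives
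\begin{equation}\label{eq:poisson}
\Big\langle\Big|\int v\,\d q\Big|^2\Big\rangle\le V\int_\T|v|^2
\end{equation}
for bounded, piecewise continuous $v$.

\emph{Step 2: lower bound on the screening.} Let $Q_j:=q(I_j)$, and let $\theta(t):=q([j,t])-(t-j)Q_j$ for $t\in I_j$. Then $q=\sum_jQ_j\one_{I_j}+\theta'$. At each frequency we use $|a+a'|^2\le(1+\delta)|a|^2+(1+\delta^{-1})|a'|^2$ with $\delta(\omega)=\min(1,|\omega|)$. This yields
\[
\mathcal E(q)\le\langle Q,U_1Q\rangle+C_1\sum_j\int_{I_j}\theta^2,\qquad
U_1(k):=\sum_{l\in\Z}(1+\delta(k_l))\,G_0(k_l)\sinc^2\frac{k_l}2 .
\]
Note that $U_1(k)=2\pi/(\alpha|k|)+O(1)$.

Replace $\mathcal E$ by this upper bound. Since $\theta|_{I_j}$ depends only on the charges in $I_j$, the law of $Q$ becomes $\langle\cdot\rangle_{U_1,p_1}$. Here $p_1$ is the law of the total charge for Poisson charges on $I_0$ weighted by $\exp(-\frac12C_1\int_{I_0}\theta^2)$. It is even and strictly positive. By Lemma \ref{lm:ginibre}(b) and $m\to\infty$, it satisfies the hypothesis of Corollary \ref{cor:p} with $e^b=p_1(0)^2/p_1(1)^2$.

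We have $\hat q(k)-\hat Q(k)=\int v\,\d q$ with $|v|\le|k|$. So \eqref{eq:muS} and \eqref{eq:poisson} give
\begin{equation}\label{eq:lower}
\sqrt{1-\mu_N(k)}\ \ge\ (1-C|k|)\sqrt{s_{U_1,p_1}(k)}-C|k|^{1/2},\qquad k\in\mathbb B.
\end{equation}

\emph{Step 3: upper bound on the screening.} Write $q=n'$, where $n:\T\to\Z$ is right-continuous and defined up to a constant. Let $y_j:=\int_{I_j}n$. Then $|\hat y(k)|\le\sum_l|\hat n(k_l)\sinc(k_l/2)|$, and the Cauchy-Schwarz inequality gives
\[
\mathcal E(q)\ge\langle y,A_2y\rangle,\qquad
\frac1{A_2(k)}:=\sum_{l\in\Z}\frac{\sinc^2(k_l/2)}{k_l^2\,G_0(k_l)} .
\]
Note that $U_2:=4\pi^2/A_2=2\pi\alpha/|k|+O(1)$.

Replace $\mathcal E$ by this lower bound in \eqref{eq:mesh}, and delete the terms $q_t^2$ with $t\in\Z$. The form remains positive definite. The values $n(j)$ are now summed freely over $\Z$, and
\[
y_j=n(j)+\sum_{j<t<j+1}(j+1-t)\,q_t .
\]
For Poisson charges, the last sum is $0$ if $I_j$ is empty, which has probability $e^{-V}$. Otherwise it is uniform modulo $1$. Hence the law of $y$ converges to that of Lemma \ref{lm:dual}, with $A=A_2$ and $\varpi=e^{-V}\sum_{n\in\Z}\delta_n+(1-e^{-V})\d y$. The Fourier coefficients of $\varpi$ are $p_2(0)=1$ and $p_2(n)=e^{-V}$ for $n\neq0$. They satisfy the hypothesis of Corollary \ref{cor:p} with $b=2V$.

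Let $u$ be the piecewise linear function that agrees with $e^{-\i kt}$ on $\Z$. Then $|\int u\,\d q|=|1-e^{\i k}||\hat y(k)|$ and $|u-e^{-\i kt}|\le k^2$. Moreover $G_0(k)|1-e^{\i k}|^2/A_2(k)=1+O(|k|)$. So \eqref{eq:dual2}, \eqref{eq:muS} and \eqref{eq:poisson} give
\begin{equation}\label{eq:upper}
\sqrt{1-\mu_N(k)}\ \le\ (1+C|k|)\sqrt{1-s_{U_2,p_2}(k)}+C|k|^{1/2},\qquad k\in\mathbb B.
\end{equation}

\emph{Step 4: conclusion.} The kernels $U_1$ and $U_2$ have indices $1/\alpha$ and $\alpha$, and both are critical if $\alpha=1$. By Corollary \ref{cor:p}, part (i) follows from \eqref{eq:upper}, part (ii) from \eqref{eq:lower}, and part (iii) from the two together.
\end{proof}

\section{The critical gas as a determinant}\label{sec:det}

Fix $0<r<1/2$, and let $E_j:=[j-r,j+r]$ and $E:=\bigcup_jE_j\subset\T$. A vector $u\in\mathbb C^N$ is identified with the function on $E$ that equals $u_j$ on $E_j$. We denote by $\tilde u$ its continuous extension to $\T$ that is affine on each gap. Let
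\begin{equation}\label{eq:D}
\cD(f):=\frac1{2\pi N}\sum_{\omega\in\T^*}|\omega||\hat f(\omega)|^2
=\frac1{4\pi^2}\int_\T\int_\R\frac{|f(s)-f(t)|^2}{(s-t)^2}\,\d s\,\d t .
\end{equation}
If $u_j=e^{\i kj}$, then $\tilde u-e^{\i kt}$ and its derivative are bounded by $C_r|k|$. Therefore
\begin{equation}\label{eq:step}
\cD(\tilde u-e^{\i kt})\le C_rNk^2 .
\end{equation}

We identify $\T$ with the unit circle by $t\mapsto e^{2\pi\i t/N}$. For $y\in\R^N$, let $\Phi_y$ be the continuous function on the Riemann sphere that equals $y_j$ on $E_j$ and is harmonic off $E$. The \emph{capacitance matrix} $L$ is defined by
\begin{equation}\label{eq:L}
\langle y,Ly\rangle:=\frac1{4\pi}\int_{\mathbb C}|\nabla\Phi_y|^2=\cD(\Phi_y|_\T)=\min\{\cD(f):f|_E=y\}.
\end{equation}
By Green's formula, the outward flux of $\nabla\Phi_y$ through a loop around $E_j$ is $-4\pi(Ly)_j$. The matrix $L$ is a Fourier multiplier $L(k)$, whose null space consists of the constants. We set $B(k):=1/L(k)$ for $k\in\mathbb B$. The next lemma is proven in Appendix \ref{app:cap}.

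\begin{lemma}\label{lm:cap}
The following bounds hold for all $N$ and $k\in\mathbb B$.
\begin{itemize}
\item[(a)] $L(k)\le C_r|k|$.
\item[(b)] If $U$ has index $\Delta>1$, there are $r$ and $c>0$ such that $U(k)\ge B(k)+c/|k|$.
\item[(c)] If $U$ is critical, there is an $r$ such that $U(k)\le B(k)$.
\end{itemize}
\end{lemma}

For $h\in\R^N$ define
\begin{equation}\label{eq:theta}
\Theta(h):=\sum_{q\in\cQ}e^{-\frac12\langle q,Bq\rangle+\i q\cdot h}
=\mathrm{const}\sum_{n\in\Z^N/\Z(1,\dots,1)}e^{-\frac12\langle h-2\pi n,L(h-2\pi n)\rangle}.
\end{equation}
The second expression comes from Poisson summation, and shows that $\Theta>0$.

Let $P_+$ and $P_-$ be the projections in $L^2(\T)$ onto the frequencies $\omega\ge0$ and $\omega<0$. Let $\Pi_k$ be the projection onto $|\omega|\le k$. We set
\[
\Hi:=P_+-P_-,\qquad K:=\one_E\Hi\one_E\quad\text{on }L^2(E).
\]
Elements of $L^2(E)$ are extended by zero to $\T$. In the Fourier basis one checks that
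\begin{equation}\label{eq:comm}
\|[\Hi,v]\|_{\mathrm{HS}}^2=4\cD(v),\qquad\text{and}\qquad[\Hi,v]=\Pi_k[\Hi,v]\Pi_k\ \text{ if }\ v=\Pi_kv .
\end{equation}
Off the diagonal, the integral kernel of $\Hi$ is smooth and has modulus $|N\sin(\pi(s-t)/N)|^{-1}$. So, with $\one_j:=\one_{E_j}$, the operator $\one_iK\one_j$ is trace class for $i\ne j$.

For $\varphi\in(\mathbb C\setminus\{0\})^N$ we define
\begin{equation}\label{eq:W}
W(\varphi):=\varphi+K\varphi K,\qquad Y(\varphi):=\varphi^{-1}W(\varphi)W(1)^{-1},\qquad F(\varphi):=\det Y(\varphi).
\end{equation}
Since $\varphi^{-1}K\varphi-K$ is trace class, $F$ is well defined and holomorphic.

\begin{proposition}\label{prop:det}
For all $h\in\R^N$, we have $\Theta(h)=\Theta(0)F(e^{\i h})$.
\end{proposition}

This is a form of bosonization on a hyperelliptic curve; related formulas appear in \cite{Fa,KK}. We give a direct proof, which rests on the following standard fact.

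\begin{lemma}\label{lm:index}
Let $A$ be bounded and invertible on $L^2(E)$, with $\one_iA\one_j$ trace class for $i\neq j$. Let $\iota_j$ be the Fredholm index of $\one_jA\one_j$ on $L^2(E_j)$. Then $\det(\varphi^{-1}A\varphi A^{-1})=\prod_j\varphi_j^{\iota_j}$.
\end{lemma}

\begin{proof}
Write $\varphi=e^u$. The logarithmic derivative of $s\mapsto\det(e^{-su}Ae^{su}A^{-1})$ is the constant $\Tr(AuA^{-1}-u)$. Let $a:=\one_jA\one_j$ and $a':=\one_jA^{-1}\one_j$. Splitting the trace over $L^2(E_j)$ and its complement, and using cyclicity in the second part, we find
\[
\Tr(A\one_jA^{-1}-\one_j)=\Tr(aa'-\one_j)+\Tr(\one_j-a'a).
\]
The right side equals $\iota_j$, by the trace formula for the index.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:det}]
We show that $F$ has the quasi-periodicity of a theta function. Let $q\in\cQ$ and $y:=Bq$. The harmonic conjugate $\Phi_y^*$ has period $-4\pi q_j$ around $E_j$. Hence
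\[
\psi:=\exp\tfrac12(\Phi_y+\i\Phi_y^*)
\]
is single-valued and holomorphic off $E$, including at infinity, and $\psi^{\pm1}$ are bounded. Let $\psi_+$ and $\psi_-$ be its boundary values on the circle from inside and from outside. They are continuous, by Schwarz reflection, in a square root coordinate at the endpoints of $E_j$. They agree outside the interior of $E$. On $E_j$ we have $|\psi_\pm|^2=e^{y_j}$, and $\psi_+/\psi_-$ winds $q_j$ times around $0$.

Let $T:=\psi_+P_++\psi_-P_-$. By analyticity $P_\pm T=\psi_\pm P_\pm$, and $T^{-1}$ is obtained by replacing $\psi$ with $1/\psi$. Off $E$ we have $Tf=\psi f$. So $T$ restricts to an invertible operator on $L^2(E)$, which we again call $T$. For $f,f'\in L^2(E)$,
\[
\langle f,W(\varphi)f'\rangle=2\sum_\pm\int_E\varphi\,\overline{P_\pm f}\,P_\pm f' .
\]
Therefore $W(e^y\varphi)=T^*W(\varphi)T$. Inserting this into \eqref{eq:W} gives
\begin{equation}\label{eq:factor}
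Y(e^y\varphi)=e^{-y}\big(\varphi^{-1}T^*\varphi\,T^{*-1}\big)\big(T^*Y(\varphi)T^{*-1}\big)e^{y}\,Y(e^y).
\end{equation}

On $L^2(E)$ we have $T=\frac12(\psi_++\psi_-)+\frac12(\psi_+-\psi_-)K$, so Lemma \ref{lm:index} applies to $T^*$. Let $\chi$ equal $\psi_+/\psi_-$ on $E_j$ and $1$ elsewhere. The operator $\chi P_++P_-=1+(\chi-1)P_+$ has index $-q_j$, by the index theorem for Toeplitz operators with continuous symbol. It is triangular with respect to $L^2(E_j)\oplus L^2(\T\setminus E_j)$, with diagonal blocks $\psi_-^{-1}\one_jT\one_j$ and $1$. Thus $\one_jT^*\one_j$ has index $q_j$, and \eqref{eq:factor} yields
\begin{equation}\label{eq:quasi}
F(e^{Bq}\varphi)=F(e^{Bq})\,F(\varphi)\prod_j\varphi_j^{q_j}.
\end{equation}

Next we check that $F(\varphi)>0$ if all $\varphi_j>0$. In that case $W(\varphi)\ge\min_j\varphi_j$, so $F(\varphi)\neq0$. Taking adjoints and conjugating by $\varphi^{-1}W(1)$, we get
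\[
\overline{F(\varphi)}=F(\varphi)\det\big(W(1)\varphi^{-1}W(1)^{-1}\varphi\big).
\]
The last determinant is $1$ by Lemma \ref{lm:index}, because $W(1)$ is self-adjoint. So $F(\varphi)$ is real, and it is positive by continuity from $F(1)=1$.

Since $F$ is homogeneous of degree zero, its Laurent series can be written as
\[
F(\varphi)=\sum_{n\in\cQ}a_n\,e^{-\frac12\langle n,Bn\rangle}\prod_j\varphi_j^{n_j}.
\]
Equation \eqref{eq:quasi} says that $a_n=c_qa_{n-q}$, where $c_q:=F(e^{Bq})e^{-\frac12\langle q,Bq\rangle}>0$. Hence $a_q=c_qa_0$, $a_0\neq0$ and $c_{q+q'}=c_qc_{q'}$. Now $F$ is invariant under cyclic shifts. So $c_q$ takes the same value on the $N$ generators $e_j-e_{j+1}$ of $\cQ$. Their sum is zero, so this positive value is $1$. Thus $a_n$ is constant.
\end{proof}

In particular, $W(e^{\i h})$ is invertible for real $h$. We shall use Proposition \ref{prop:det} through its second derivative.

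\begin{corollary}\label{cor:hess}
Let $h,u\in\R^N$, $R:=W(e^{\i h})^{-1}$ and $X:=\i[K,u]$. Then
\[
-\partial_s^2\log\Theta(h+su)\big|_{s=0}=\Tr(XR^*XR).
\]
\end{corollary}

\begin{proof}
Let $\varphi:=e^{\i h}$, $K_t:=e^{-\i tu}Ke^{\i tu}$ and $A_s:=\varphi^{-1}K_s\varphi$. For small $s,t$ define
\[
\tau(s,t):=\Tr\big(A_s'\,K_t(1+A_sK_t)^{-1}\big).
\]
By Proposition \ref{prop:det}, $\tau(s,0)=\partial_s\log\Theta(h+su)$. Unitary invariance of the trace gives $\tau(s,t)=\tau(s-t,0)$. Hence, at $s=t=0$,
\[
-\partial_s\tau=\partial_t\tau=\Tr\big(A_0'(1+KA_0)^{-1}K_0'(1+A_0K)^{-1}\big).
\]
Now insert $K_0'=X$, $A_0'=\varphi^{-1}X\varphi$, $(1+A_0K)^{-1}=R\varphi$ and $(1+KA_0)^{-1}=\varphi^{-1}R^*$.
\end{proof}

\section{Uniform invertibility of the Feshbach-Schur operator}\label{sec:FS}

From now on $\varphi=e^{\i h}$ with $h\in\R^N$. For $\lambda\in\mathbb C$ let
\[
W_\lambda:=\varphi+\lambda K\varphi K .
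\]
This is the Feshbach-Schur operator of the two-component fermion operator $\big(\begin{smallmatrix}\varphi&\lambda K\\-K&\varphi^{-1}\end{smallmatrix}\big)$ with respect to its first component. A Neumann series inverts it for $|\lambda|<1$. We need the borderline value $\lambda=1$, and this is where the gaps between the conductors are used.

\begin{proposition}\label{prop:inv}
There is a $c_0\in(0,1)$, depending only on $r$, such that $\|W_\lambda^{-1}\|\le2/c_0$ for all $N$, all $h\in\R^N$, and all $\lambda$ in
\[
\mathcal O:=\{\lambda\in\mathbb C:\operatorname{dist}(\lambda,[0,1])<c_0/2\}.
\]
\end{proposition}

\begin{proof}
Let $f\in L^2(E)$ with $\|f\|=1$, and set
\[
m(f):=\Re\langle f,\varphi^{-1}W_1f\rangle=1+\Re\langle K\varphi f,\varphi Kf\rangle .
\]
It suffices to show that $m(f)\ge c_0$. Indeed, then $\Re\,\varphi^{-1}W_\lambda\ge c_0$ for $\lambda\in[0,1]$ by convexity, and $\|W_\lambda-W_{\lambda'}\|\le|\lambda-\lambda'|$.

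Let $\delta:=\|\one_{\T\setminus E}\Hi f\|$. Since $\Hi$ is unitary, $\|Kf\|^2=1-\delta^2$. We have the two bounds
\begin{equation}\label{eq:two}
m(f)\ge1-\|Kf\|\ge\delta^2/2,\qquad m(f)\ge1-\|[K,\varphi]f\|\ge1-\|[\Hi,\tilde\varphi]f\| .
\end{equation}
We show that the second one is effective when $\delta$ is small.

The function $\tilde\varphi$ is bounded by $1$ and has Lipschitz constant at most $2/(1-2r)$. Convolve it with a narrow probability density that has a finite first moment and a compactly supported Fourier transform. This gives $\Omega=\Omega(r)$ and a function $v=\Pi_\Omega v$ with $|v|\le1$ and $|v-\tilde\varphi|\le1/8$. By \eqref{eq:comm},
\begin{equation}\label{eq:low}
\|[\Hi,\tilde\varphi]f\|\le\tfrac14+2\|\Pi_\Omega f\| .
\end{equation}

To estimate the last term we follow a known proof of the Logvinenko-Sereda theorem \cite{HJ}. Let $\mathcal P$ be the Fourier multiplier $e^{-|\omega|}$, that is, convolution with the Poisson kernel. Then $\mathcal P\one_{\T\setminus E}\ge\vartheta$ for some $\vartheta=\vartheta(r)>0$. The functions $f_\pm:=P_\pm f$ equal $\pm\frac12\Hi f$ off $E$. Since $f_+$ and $\overline{f_-}$ lie in the Hardy space, $\log|\mathcal Pf_\pm|\le\mathcal P\log|f_\pm|$. For $a\ge0$, Jensen's inequality then gives
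\[
e^{a\vartheta}|\mathcal Pf_\pm|^2\le\exp\mathcal P\big(\log|f_\pm|^2+a\one_{\T\setminus E}\big)\le\mathcal P\big(|f_\pm|^2e^{a\one_{\T\setminus E}}\big).
\]
Integrating over $\T$, we get $\|\mathcal Pf_\pm\|^2\le e^{-a\vartheta}(1+e^a\delta^2)$. Taking $e^a=\delta^{-2}$, or $a\to\infty$ if $\delta=0$, we obtain
\[
\|\Pi_\Omega f\|\le e^\Omega\|\mathcal Pf\|\le2e^\Omega\delta^\vartheta .
\]
Hence there is a $\delta_0(r)\in(0,1)$ such that the right side of \eqref{eq:low} is at most $1/2$ whenever $\delta\le\delta_0$. By \eqref{eq:two}, $m(f)\ge\delta_0^2/2$ in all cases.
\end{proof}

\section{Soft mode estimate for the Feshbach-Schur operator}\label{sec:soft}

Let $0<\varepsilon\le1$. We call a random vector $h\in\R^N$ \emph{$\varepsilon$-rough} if it is the sum of two independent vectors, one of which is centered Gaussian with covariance $N^{-1}\sum_{k\in\mathbb B}\varepsilon|k|^{-1}e^{\i k(i-j)}$. Nothing is assumed about the other one. The central estimate of the paper is the following.

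\begin{theorem}\label{thm:soft}
There are $C,\gamma>0$, depending only on $r$ and $\varepsilon$, such that
\[
\EE\big\|\Pi_kW(e^{\i h})^{-1}f\big\|^2\le Ck^\gamma\|f\|^2
\]
for every $\varepsilon$-rough $h$, every deterministic $f\in L^2(E)$, and $2\pi/N\le k\le\pi$.
\end{theorem}

We first show how it completes the proof of our results.

\begin{proof}[Proof of Theorem \ref{thm:gas}]
We may assume that $k>0$. Let $u_j=u^0(j)$, where $u^0(t)$ is $\cos kt$ or $\sin kt$. Then $|\hat q(k)|^2$ is the sum of $(q\cdot u)^2$ over these two choices.

(i) Choose $r$ as in Lemma \ref{lm:cap}(b). Let $h$ be centered Gaussian with covariance $U-B$ on the vectors of sum zero, and denote its expectation by $\EE_0$. Then
\[
\sum_{q\in\cQ}e^{-\frac12\langle q,Uq\rangle+\i sq\cdot u}=\EE_0\,\Theta(h+su).
\]
Let $\EE[\,\cdot\,]:=\EE_0[\,\cdot\,\Theta(h)]/\EE_0\Theta(h)$. We differentiate twice in $s$. Since $\Theta>0$, we have $-\Theta''/\Theta\le-(\log\Theta)''$, and Corollary \ref{cor:hess} gives
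\begin{equation}\label{eq:var}
\langle(q\cdot u)^2\rangle_U\le\EE\Tr(XR^*XR).
\end{equation}

Insert the second expression in \eqref{eq:theta} into the definition of $\EE$ and complete the square. Conditionally on $n$, the vector $h$ is Gaussian with covariance $((U-B)^{-1}+L)^{-1}$, and only its mean depends on $n$. By Lemma \ref{lm:cap}(a),(b), this covariance is at least $\varepsilon/|k|$, with $\varepsilon$ independent of $N$. So $h$ is $\varepsilon$-rough under $\EE$.

Extend $R$ by zero to $L^2(\T)$, and let $X_0:=\i[\Hi,u^0]$. Then $X=\one_E(X_0+\i[\Hi,\tilde u-u^0])\one_E$. By \eqref{eq:step} and \eqref{eq:comm}, the two terms have squared Hilbert-Schmidt norms at most $CNk$ and $CNk^2$. Moreover $X_0=\Pi_kX_0\Pi_k$ and $\|X_0\|\le2$. Using Proposition \ref{prop:inv}, we get
\[
\Tr(XR^*XR)\le|\Tr(X_0R^*X_0R)|+CNk^{3/2}\le4\|\Pi_kR\,\Pi_k\|_{\mathrm{HS}}^2+CNk^{3/2}.
\]
The range of $\Pi_k$ has an orthonormal basis of at most $Nk$ plane waves. Apply Theorem \ref{thm:soft} to their restrictions to $E$. By \eqref{eq:var}, this yields $\langle(q\cdot u)^2\rangle_U\le CN(k^{1+\gamma}+k^{3/2})$. Since $U(k)\le C/k$, part (i) follows.

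(ii) This follows from (i) and \eqref{eq:selfdual}.

(iii) Choose $r$ as in Lemma \ref{lm:cap}(c). At $h=0$ we have $R=(1+K^2)^{-1}\ge\frac12$. By Lemma \ref{lm:ginibre}(a) and Corollary \ref{cor:hess},
\[
\langle(q\cdot u)^2\rangle_U\ge\langle(q\cdot u)^2\rangle_B=\Tr(XRXR)\ge\tfrac14\|X\|_{\mathrm{HS}}^2 .
\]
The squared modulus of the kernel of $\Hi$ is $\pi^{-2}\sum_{l\in\Z}(s-t+lN)^{-2}$. Summing over the two choices of $u$, we obtain
\[
\langle|\hat q(k)|^2\rangle_U\ge cN\sum_{j\ge1}j^{-2}|1-e^{\i kj}|^2\ge cNk .
\]
Thus $s_U\ge c$. The same holds for $U^*$, and \eqref{eq:selfdual} gives $s_U\le1-c$.
\end{proof}

It remains to prove Theorem \ref{thm:soft}. We do this with two lemmata. Let
\[
w_k(\omega):=\min(1,k^2/\omega^2),\qquad \|g\|_k^2:=\EE\,N^{-1}\sum_{\omega\in\T^*}w_k(\omega)|\hat g(\omega)|^2
\]
for a random element $g$ of $L^2(\T)$. This norm increases with $k$, and $\EE\|\Pi_kg\|^2\le\|g\|_k^2\le\EE\|g\|^2$.

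For $\rho\ge2$ and $2\pi/N\le k<\pi/\rho$, consider the Gaussian field
\begin{equation}\label{eq:xi}
\xi(t):=\sum_{\kappa\in\T^*,\ k<\kappa\le\rho k}\sigma_\kappa(a_\kappa\cos\kappa t+b_\kappa\sin\kappa t),\qquad\sigma_\kappa^2:=\frac{2\varepsilon}{N\kappa},
\end{equation}
where $a_\kappa,b_\kappa$ are independent standard normal variables. Comparison with integrals gives
\begin{equation}\label{eq:sums}
\frac\varepsilon\pi\log\frac\rho2\le\sum_\kappa\sigma_\kappa^2\le1+\log\rho,\qquad\sum_\kappa\sigma_\kappa^2\kappa^2\le\rho^2k^2 .
\end{equation}
An $\varepsilon$-rough vector can be written as $h_j=\xi(j)+h'_j$, with $h'$ independent of $\xi$. The first lemma says that multiplication by $e^{-\i\xi}$ moves weight away from the low frequencies.

\begin{lemma}\label{lm:spread}
There is a $\rho\ge2$, depending only on $\varepsilon$, such that
\[
\|e^{-\i\xi}G\|_k\le\tfrac14\|e^{-\i\xi}G\|_{\rho^2k}
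\]
for every square integrable random $G\in L^2(\T)$ that is independent of $\xi$.
\end{lemma}

\begin{proof}
We have $\EE e^{\i(\xi(s)-\xi(t))}=\exp(-\sum_\kappa\sigma_\kappa^2(1-\cos\kappa(s-t)))$. This is the characteristic function of a compound Poisson variable $Z$, with jumps $\pm\kappa$ at rate $\sigma_\kappa^2/2$ each. Therefore, for every $\ell>0$,
\[
\|e^{-\i\xi}G\|_\ell^2=N^{-1}\sum_\omega\EE|\hat G(\omega)|^2\ \EE\,w_\ell(\omega+Z).
\]
So it suffices to prove that, for all $\omega$,
\begin{equation}\label{eq:goal}
\EE\,w_k(\omega+Z)\le\tfrac1{16}\,\EE\,w_{\rho^2k}(\omega+Z).
\end{equation}

Condition on the number $\mathcal N$ of jumps and on their sizes, which all exceed $k$. The signs remain independent and symmetric. By the Littlewood-Offord-Erd\H os inequality \cite{Er}, $Z$ lies in a given interval of length $k$ with conditional probability at most $2^{-\mathcal N}\binom{\mathcal N}{\lfloor\mathcal N/2\rfloor}\le(1+\mathcal N)^{-1/2}$. Summing over intervals, we get
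\[
\EE\,w_k(\omega+Z)\le C\,\EE(1+\mathcal N)^{-1/2}\le\delta(\rho).
\]
By \eqref{eq:sums}, $\delta(\rho)$ can be taken to depend only on $\rho$ and $\varepsilon$, and to tend to $0$ as $\rho\to\infty$. Also $\EE Z^2\le\rho^2k^2$. Distinguishing whether $|Z|\le|\omega|/2$, we find $\EE\,w_k(\omega+Z)\le8\rho^2k^2/\omega^2$. Together, these bounds give
\[
\EE\,w_k(\omega+Z)\le\max\big(\delta(\rho),8\rho^{-2}\big)\,w_{\rho^2k}(\omega).
\]
On the other hand, $|Z|\le\rho^2k$ with probability at least $1/2$, and in that case $w_{\rho^2k}(\omega+Z)\ge\frac14w_{\rho^2k}(\omega)$. Hence \eqref{eq:goal} holds for large $\rho$.
\end{proof}

\begin{lemma}\label{lm:small}
There are $\lambda_0,C,\gamma>0$, depending only on $\varepsilon$, such that $\|W_\lambda^{-1}f\|_k\le Ck^\gamma\|f\|$ for $|\lambda|\le\lambda_0$ and for $h,f,k$ as in Theorem \ref{thm:soft}.
\end{lemma}

\begin{proof}
Let $\|f\|=1$, $|\lambda|\le1/2$ and $g:=W_\lambda^{-1}f$. Then $\|W_\lambda^{-1}\|\le2$ and $\|g\|\le2$. Fix $\rho$ as in Lemma \ref{lm:spread}, and assume that $k<\pi/\rho$.

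Let $u^0(t)$ be $\cos\kappa t$ or $\sin\kappa t$ with $\kappa\le\rho k$. Set $u_j:=u^0(j)$, and let $\partial_u$ be the derivative with respect to $h$ in the direction $u$. Since $\partial_uW_\lambda=\i W_\lambda u+\i\lambda K\varphi[u,K]$, we have
\[
\partial_ug=-\i ug-\i\lambda W_\lambda^{-1}K\varphi\,[u,K]g .
\]
On $E$ we have $|u-u^0|\le\rho k$. By \eqref{eq:comm}, $\|[u^0,\Hi]g\|\le2\|\Pi_{\rho k}g\|$. Consequently
\begin{equation}\label{eq:ward}
\|\partial_ug+\i u^0g\|\le C\big(|\lambda|\,\|\Pi_{\rho k}g\|+\rho k\big).
\end{equation}

Write $h_j=\xi(j)+h_j'$ as above, and let $G:=\EE[e^{\i\xi}g\,|\,h']$. The derivative of $e^{\i\xi}g$ with respect to $a_\kappa$ or $b_\kappa$ is $\sigma_\kappa e^{\i\xi}(\partial_ug+\i u^0g)$, with the corresponding choice of $u^0$. We apply the Gaussian Poincar\'e inequality in these variables, conditionally on $h'$. With \eqref{eq:sums} and \eqref{eq:ward}, it gives
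\[
d:=\big(\EE\|g-e^{-\i\xi}G\|^2\big)^{1/2}\le C_\rho\big(|\lambda|\,\|g\|_{\rho^2k}+k\big).
\]
Since $G$ is independent of $\xi$, Lemma \ref{lm:spread} implies
\[
\|g\|_k\le\|e^{-\i\xi}G\|_k+d\le\tfrac14\|g\|_{\rho^2k}+2d .
\]
Choose $\lambda_0\le1/2$ with $2C_\rho\lambda_0\le1/4$. For $|\lambda|\le\lambda_0$ we obtain
\[
\|g\|_k\le\tfrac12\|g\|_{\rho^2k}+2C_\rho k,\qquad 2\pi/N\le k<\pi/\rho .
\]
Given $k\in[2\pi/N,\pi]$, let $n\ge0$ be the first integer with $\rho^{2n}k\ge\pi/\rho$. Using the last inequality $n$ times, and $\|g\|\le2$, we find $\|g\|_k\le C2^{-n}$. This proves the lemma with $\gamma=\log2/(2\log\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:soft}]
Let $\|f\|=1$, and keep the law of $h$ fixed. By Proposition \ref{prop:inv}, $\lambda\mapsto W_\lambda^{-1}f$ is holomorphic on $\mathcal O$ with values in the Hilbert space of square integrable random functions. Hence $\lambda\mapsto\log\|W_\lambda^{-1}f\|_k$ is subharmonic on $\mathcal O$, and it is at most $\log(2/c_0)$.

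By Lemma \ref{lm:small}, it is at most $\log(Ck^\gamma)$ on the disc $|\lambda|\le\lambda_0$, where we may assume that $\lambda_0<c_0/2$. Let $\vartheta>0$ be the harmonic measure of the circle $|\lambda|=\lambda_0$ in the domain $\mathcal O\setminus\{|\lambda|\le\lambda_0\}$, seen from $\lambda=1$. It depends only on $r$ and $\varepsilon$. The maximum principle gives
\[
\|W_1^{-1}f\|_k\le(Ck^\gamma)^\vartheta(2/c_0)^{1-\vartheta}.
\]
Since $W_1=W(e^{\i h})$, the theorem follows.
\end{proof}

\appendix

\section{Correlation inequalities}\label{app:corr}

The first lemma is known \cite{FP,RS}. The second is a comparison in the spirit of Wells' inequality \cite{We}. Both proofs use Ginibre's duplication of variables \cite{Gi}.

\begin{lemma}\label{lm:ginibre}
Let $\mathcal L$ be a lattice, and give $q\in\mathcal L$ the weight $e^{-\frac12\mathcal A(q)}$, where $\mathcal A$ is a positive definite quadratic form. Let $u$ be a real linear form.
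\begin{itemize}
\item[(a)] The variance $\langle u(q)^2\rangle$ is non-increasing in $\mathcal A$.
\item[(b)] If $u$ is integer-valued and $p$ is the law of $u(q)$, then $p(n)^2p(1)^2\le p(0)^2p(n+1)p(n-1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $q'$ be an independent copy of $q$, and set $z:=q+q'$, $z':=q-q'$. The pair $(z,z')$ has weight $e^{-\frac14\mathcal A(z)-\frac14\mathcal A(z')}$ on the set $z\equiv z'\bmod2\mathcal L$. So $z$ and $z'$ are independent and identically distributed, conditionally on their common class.

(a) For any linear form $v$, it follows that
\[
\operatorname{Cov}\big(u(q)^2,v(q)^2\big)=\tfrac12\,\EE\big[u(z)v(z)\,u(z')v(z')\big]\ge0 .
\]
Thus $\langle u(q)^2\rangle$ does not increase when $tv^2$, $t\geq0$, is added to $\mathcal A$. Every non-negative form is a sum of such squares.

(b) The probability that $u(z)=n+1$ and $u(z')=n-1$ is $p(n)p(1)$. The probability that $u(z)=u(z')=n\pm1$ is $p(n\pm1)p(0)$. The claim is the Cauchy-Schwarz inequality for the average over the class.
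\end{proof}

\begin{lemma}\label{lm:wells}
Let $p$ be as in Corollary \ref{cor:p}. Then $\langle(q\cdot u)^2\rangle_{U,p}\ge\langle(q\cdot u)^2\rangle_{U+b+2}$ for all $u\in\R^N$.
\end{lemma}

\begin{proof}
Let $q$ and $q'$ be independent samples of the two measures, and set $z:=q+q'$, $z':=q-q'$. The difference of the two variances is a positive multiple of the absolutely convergent sum
\[
\sum_{z,z'\in\Z^N}\Psi(z)\Psi(z')\prod_j\mathcal M(z_j,z'_j),\qquad\Psi(z):=\one_\cQ(z)\,(z\cdot u)\,e^{-\frac14\langle z,Uz\rangle}.
\]
Here $\mathcal M(n+m,n-m):=p(n)e^{-(b+2)m^2/2}$ for $n,m\in\Z$, and all other entries of $\mathcal M$ vanish. It suffices to show that the symmetric matrix $\mathcal M$ is positive semidefinite.

By hypothesis $\log p(n)+bn^2/2$ is convex. Hence $p(n)\le e^{bm^2/2}\sqrt{p(n+m)p(n-m)}$. So the matrix $\mathcal M(i,j)/\sqrt{p(i)p(j)}$ has diagonal entries $1$, and its off-diagonal row sums are at most $\sum_{m\ne0}e^{-m^2}<1$. It is therefore positive semidefinite.
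\end{proof}

\section{Capacity estimates}\label{app:cap}

We prove Lemma \ref{lm:cap}. For $y_j=e^{\i kj}$, the minimizer in \eqref{eq:L} satisfies $f(t+1)=e^{\i k}f(t)$, by uniqueness. Therefore
\begin{equation}\label{eq:bloch}
L(k)=\min\Big\{\frac1{2\pi}\sum_{l\in\Z}|k+2\pi l||f_l|^2\ :\ \sum_lf_le^{2\pi\i lt}=e^{-\i kt}\ \text{ for }|t|\le r\Big\}.
\end{equation}

(a) Use $\tilde y$ as a trial function in \eqref{eq:L}, together with \eqref{eq:step} and $\cD(e^{\i kt})=N|k|/2\pi$.

(b) Let $r\ge1/4$. Averaging the constraint in \eqref{eq:bloch} over $|t|\le1/4$ gives $\sum_lf_l\sinc(\pi l/2)=\sinc(k/4)$. By the Cauchy-Schwarz inequality,
\[
B(k)\le\frac{2\pi}{\sinc^2(k/4)}\sum_l\frac{\sinc^2(\pi l/2)}{|k+2\pi l|}\le\frac{2\pi}{|k|}+C,
\]
with $C$ independent of $r$. Since $\Delta>1$, there are $k_0,c>0$, independent of $r$, such that $U-B\ge c/|k|$ for $|k|\le k_0$.

Next, keeping only neighboring conductors in the double integral \eqref{eq:D}, we get
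\[
L(k)\ge\frac{|1-e^{\i k}|^2}{4\pi^2}\int_{E_0}\int_{E_1}\frac{\d s\,\d t}{(s-t)^2}.
\]
The integral diverges as $r\to1/2$. So for $r$ close to $1/2$ we have $B(k)\le\frac12\inf U$ for all $|k|\ge k_0$. This proves (b).

(c) Choose $b\ge1$ such that $U(k)\le2\pi(1+b|k|)/|k|$, and let $0<\delta<1$. Points have zero $H^{1/2}$ capacity. So there is a smooth $1$-periodic function $\zeta$ of mean zero, equal to $1$ near $0$, whose Fourier coefficients satisfy $\sum_l|l||\zeta_l|^2\le\delta$.

Let $v$ be the periodization of $\chi(t/r)(e^{-\i kt}-1)$, where $\chi\in C_0^\infty(\R)$ equals $1$ on $[-1,1]$. For small $r$ we have $\zeta=1$ on $E_0$ and, by scaling, $|v_0|^2+\sum_l|l||v_l|^2\le\delta^2k^2$. With $a:=b|k|/(1+b|k|)$, the function $1-a+a\zeta+v$ satisfies the constraint in \eqref{eq:bloch}. Hence
\[
L(k)\le\frac{|k|}{2\pi(1+b|k|)^2}+C\delta b^2k^2,
\]
with an absolute constant $C$. If $\delta$ is small in terms of $b$, the right side is at most $|k|/(2\pi(1+b|k|))$ for all $|k|\le\pi$. Thus $B\ge U$. \qed

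\section{List of notations}\label{app:notations}

\noindent\textbf{Sets}\\
$\T=\R/N\Z$, \ $\T^*=\frac{2\pi}N\Z$, \ $\mathbb B=(\T^*\cap(-\pi,\pi])\setminus\{0\}$, \ $\cQ=\{q\in\Z^N:\sum q_j=0\}$, \ $E=\bigcup_j[j-r,j+r]$.\\

\noindent\textbf{Kernels and response functions}\\
$G_0$: free propagator. \ $U$: kernel of a lattice gas. \ $L=B^{-1}$: capacitance matrix. \ $\mu_N$: relative mobility. \ $s_{U,p}$: screened fraction.\\

\noindent\textbf{Operators}\\
$\Hi=P_+-P_-$, \ $K=\one_E\Hi\one_E$, \ $\Pi_k=\one_{|\omega|\le k}$, \ $W_\lambda=\varphi+\lambda K\varphi K$, \ $R=W_1^{-1}$, \ $X=\i[K,u]$.

\end{document}
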